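\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}
\newcommand{\rH}{\mathrm H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}

\title{On the specialization of fibrations and the growth of plurigenera}
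\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A fibration over a $p$-adic ring of integers may acquire an inseparable factor on the special fibre. We bound the height of this factor by $\lfloor\log_p(pe/(p-1))\rfloor$, where $e$ is the ramification index. The bound holds for every proper morphism whose source has integral special fibre. It also holds for the Iitaka fibration of a smooth projective family whose generic fibre has a good minimal model. For such a family with $e<p-1$, it follows that the plurigenera of the two fibres agree to leading order, in every dimension and every Kodaira dimension. Other applications extend theorems of Raynaud, Bondarko and Li--Liu to singular schemes and to non-commutative group schemes. Two examples show that the thresholds on $e$ are sharp.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

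Fix a complete discrete valuation ring $\cO_K$ of characteristic $0$, with algebraically closed residue field $k$ of characteristic $p$ and absolute ramification index $e$. For a proper flat $\cO_K$-scheme $\cX$, write $X$ and $\cX_0$ for the generic and special fibres. Both fibres carry natural maps, such as the Albanese map and the Iitaka fibration, and one would like the map attached to $\cX_0$ to be the reduction of the map attached to $X$.

For the Albanese map, Raynaud \cite{Ray79} showed that this is so when $e<p-1$. Li and Liu \cite{LL} identified the discrepancy with $u$-torsion in prismatic cohomology, and guessed that such torsion grows only logarithmically with $e$ \cite[Question 1.12]{LL}. We show that Raynaud's threshold and a logarithmic bound hold for arbitrary fibrations, with no group structure in sight. Throughout, put
\[
h=\Big\lfloor\log_p\frac{pe}{p-1}\Big\rfloor .
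\]
This is the least integer $h\geq0$ with $p^h>e/(p-1)$. It is zero exactly when $e<p-1$.

\subsection*{Plurigenera and reduction}
Siu proved that the plurigenera $P_m$ are constant in smooth projective families over $\mathbb C$ \cite{Siu98,Siu02}. In mixed characteristic they can jump \cite{KU,Suh}. Brivio \cite{Bri} found families of terminal surface pairs in which even the leading term of $P_m$ jumps, by any prescribed power of $p$. Positive results for surfaces are in \cite{KU,EH,BBS}. Our main theorem says that, in any dimension, the leading term is controlled by the ramification.

\begin{theorem}[Theorem~\ref{iitaka}]\label{intro-pluri}
Let $\cX$ be smooth and projective over $\cO_K$ with connected fibres. Suppose that $X_{\overline K}$ has a good minimal model, and let $\kappa\geq0$ be its Kodaira dimension.
\begin{enumerate}
\item If $e<p-1$, then $P_m(\cX_0)-P_m(X)=O(m^{\kappa-1})$.
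\item For any $e$, the $p^h$-th power of every pluricanonical form on $\cX_0$ is a quotient of two pluricanonical forms that lift to $\cX$.
\item For any $e$, the ratio $P_m(\cX_0)/P_m(X)$ tends to a power of $p$ as $m\to\infty$ through the integers with $P_m(X)\neq0$.
\end{enumerate}
\end{theorem}

The hypothesis concerns characteristic $0$ only. It holds for varieties of general type \cite{BCHM}, and for varieties of dimension at most three with $\kappa\geq0$. Granting the proof of abundance and non-vanishing in the recent preprint \cite{OAI}, it holds whenever $\kappa\geq 0$, by \cite{Has}. We use no minimal model program or resolution of singularities over $\cO_K$ or $k$, and we do not assume that the canonical ring of $\cX$ or of $\cX_0$ is finitely generated.

\subsection*{Stein factorization and reduction}
The Iitaka fibration is only a rational map. For morphisms we can allow arbitrary singularities.

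\begin{theorem}[Theorem~\ref{stein}]\label{intro-stein}
Let $f\colon\cX\to\cZ$ be a proper morphism of flat $\cO_K$-schemes of finite type, with $f_*\cO_\cX=\cO_\cZ$ and $\cX_0$ integral. Let $\cX_0\to Z'\to\cZ_0$ be the Stein factorization of $f_0$.
\begin{enumerate}
\item We have $k(Z')^{p^h}\subset k(\cZ_0)$. In particular, $Z'\to\cZ_0$ is birational if $e<p-1$.
\item If $e=p-1$ and $Z'\to\cZ_0$ is not birational, then the geometric generic fibre of $\cX_0\to Z'$ has a nontrivial \'etale $\mathbb Z/p$-torsor.
\end{enumerate}
\end{theorem}

This is a statement about cohomological flatness over a discrete valuation ring with imperfect residue field. Raynaud's criterion \cite{Ray70} restricts the multiplicities of the fibre, whereas here only $e$ is restricted.

\subsection*{Albanese varieties and group schemes}

\begin{theorem}[Corollaries~\ref{albanese} and~\ref{groups}]\label{intro-groups}\leavevmode
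\begin{enumerate}
\item Let $\cX$ be proper and flat with $\cX_0$ integral, and suppose that the Albanese morphism of $X$ extends to a morphism $g$ from $\cX$ to an abelian scheme $\cA$. If $g_0$ factors through an isogeny $A'\to\cA_0$, then the kernel of this isogeny is infinitesimal of height at most $h$.
\item Let $G_1\to G_2$ be a homomorphism of finite flat group schemes, not necessarily commutative, which is an isomorphism over $K$. Then the quotient of $G_{2,k}$ by the image of $G_{1,k}$ is infinitesimal of height at most $h$.
\end{enumerate}
\end{theorem}

For smooth $\cX$, \cite[Theorem 1.1]{LL} shows that the kernel in (1) is killed by $p$ when $e<2(p-1)$, and \cite[\S4.1]{LL} asks whether singular fibres can be allowed. For commutative groups, (2) is Raynaud's theorem \cite{Ray74} when $e<p-1$, and the logarithmic bound on the exponent is due to Bondarko \cite{Bon}; see also \cite{VZ}. The new cases are singular fibres in (1) and non-commutative groups with $e\geq p-1$ in (2).

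\subsection*{Algebraic input}
All three theorems rest on one statement about a pair of ring homomorphisms.

\begin{theorem}[Theorem~\ref{core}]
Let $O$ be a discrete valuation ring of mixed characteristic with uniformizer $\pi$, ramification index $e$ and arbitrary residue field. Let $\alpha,\beta\colon C\to C'$ be homomorphisms of flat $O$-algebras whose equalizer modulo $\pi$ is a finite field extension of $O/\pi$. If $\alpha(x)\equiv\beta(x)\bmod\pi^m$ for some $m>e/(p-1)$, then $x$ is congruent modulo $\pi$ to an exact solution in the $\pi$-adic completion of $C$.
\end{theorem}

The proof uses the formula for the Bockstein of a $p$-th power, in the manner of Browder's work on $H$-spaces \cite{Bro}, together with Cartier's description of closed forms modulo exact forms.

Theorem~\ref{intro-pluri} needs two further steps. The theorem on formal functions is unavailable for a rational map, so a formal solution might not be algebraic. In Section~\ref{sec-iitaka} we show that a non-algebraic solution would force exponential growth on a sequence of ranks that grows polynomially. This comparison of ranks uses the fact that pluricanonical forms lift after a fixed twist. We prove that fact in Section~\ref{sec-lift} as a tool and claim no novelty for the method: it is the induction of Siu and P\u aun \cite{Siu02,Pau}, run with Bhatt's vanishing theorem \cite{Bha}.

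\subsection*{Examples and an open question}
Example~\ref{ex-torsion} shows that Theorem~\ref{intro-pluri}(1) fails at $e=p-1$, for every $p$ and every $\kappa$. We prove Theorem~\ref{intro-pluri} more generally for $\omega\otimes H$ with $H$ nef. In that generality, as in Theorem~\ref{intro-stein}, Example~\ref{ex-ruled} attains the height $h$ at $e=p^{h-1}(p-1)$. We leave the following open.

\begin{question}
Can the limit in Theorem~\ref{intro-pluri}(3) exceed $1$ for the untwisted canonical bundle of a smooth family?
\end{question}

\subsection*{Leitfaden}
Section~\ref{sec-geom} depends only on Section~\ref{sec-core}. Section~\ref{sec-lift} is independent of both. Section~\ref{sec-iitaka} combines Sections~\ref{sec-core} and~\ref{sec-lift}.

\subsection*{Notation and Conventions}
Rings are commutative, $\pi$ denotes a uniformizer, and a hat denotes $\pi$-adic completion. A finite pointed $k$-scheme is \emph{infinitesimal of height at most $h$} if the $p^h$-th power of every function on it is constant. For a line bundle $L$ on $\cX$, a section of $L|_{\cX_0}$ \emph{lifts} if it is the restriction of a section on $\cX$. An integer-valued function which is $O(m^{-1})$ vanishes for large $m$.

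\section{Approximate invariants and their obstructions}\label{sec-core}

\begin{notation}\label{setup}
Let $O$ be a discrete valuation ring with uniformizer $\pi$, in which $p=u\pi^e$ for a unit $u$ and $e\geq 1$. Put $N=\lfloor e/(p-1)\rfloor$. Let $\alpha,\beta\colon C\to C'$ be homomorphisms of flat $O$-algebras, and set $\partial=\beta-\alpha$. For $n\geq0$ define the subring
\[
C_n=\{x\in C:\partial x\in\pi^nC'\}.
\]
For $n\geq1$ let $E_n$ be the image of $C_n$ in $C/\pi$, and put $E=E_1$. \emph{We assume that $E$ is a field, finite over $O/\pi$.} Then the $E_n$ form a decreasing chain of fields, which stabilizes at a field $E_\infty$. Finally, let $O^\sharp$ be the equalizer of $\widehat C\rightrightarrows\widehat{C'}$.
\end{notation}

\begin{example}\label{cech}
Let $U$ be a flat separated $O$-scheme with a finite affine cover $\{U_i\}$. Take $C=\prod\cO(U_i)$ and $C'=\prod\cO(U_i\cap U_j)$, with the two restriction maps. Then
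\[
E=\rH^0(U,\cO/\pi),\qquad O^\sharp=\varprojlim\rH^0(U,\cO/\pi^n).
\]
\end{example}

\subsection{The Bockstein derivations}
Define $\delta_n\colon C_n\to C'/\pi$ by $\delta_n(x)=\pi^{-n}\partial x\bmod\pi$, and let $T_n$ be its image. Since
\[
\delta_n(\pi z)=\delta_{n-1}(z)\qquad(z\in C_{n-1}),
\]
the $T_n$ increase. The maps $\alpha$ and $\beta$ agree on $E$, and make $C'/\pi$ an $E$-vector space.

\begin{lemma}\label{bockstein}
For $n\geq1$, the subgroup $T_{n-1}$ is an $E_n$-subspace, and $\delta_n$ induces a derivation
\[
d_n\colon E_n\to(C'/\pi)/T_{n-1}
\]
with kernel $E_{n+1}$ and image $T_n/T_{n-1}$.
\end{lemma}

\begin{proof}
We have $\partial(xz)=\beta(x)\,\partial z+\alpha(z)\,\partial x$. For $x\in C_n$ and $z\in C_{n-1}$ this gives $\delta_{n-1}(xz)=\bar x\,\delta_{n-1}(z)$, which is the first assertion. For $x,z\in C_n$ it gives the Leibniz rule for $\delta_n$.

The kernel of $C_n\to E_n$ is $\pi C_{n-1}$, and $\delta_n$ maps it onto $T_{n-1}$. So $d_n$ is well defined and has the stated image. Finally, $d_n\bar x=0$ means that $\delta_n(x-\pi z)=0$ for some $z\in C_{n-1}$, that is, $x-\pi z\in C_{n+1}$.
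\end{proof}

\begin{lemma}\label{power}
Let $n\geq1$ and $x\in C_n$.
\begin{enumerate}
\item If $n\leq e/(p-1)$, then $x^p\in C_{pn}$.
\item If $n>e/(p-1)$, then $x^p\in C_{n+e}$ and $\delta_{n+e}(x^p)=\bar u\,\bar x^{p-1}\delta_n(x)$.
\item If $n=e/(p-1)$, then $\delta_{n+e}(x^p)=\bar u\,\bar x^{p-1}\delta_n(x)+\delta_n(x)^p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\beta(x)=\alpha(x)+\pi^nc$. The binomial theorem gives
\[
\partial(x^p)\equiv u\pi^{n+e}\alpha(x)^{p-1}c+\pi^{pn}c^p\pmod{\pi^{2n+e}}.
\]
Now compare $n+e$ with $pn$.
\end{proof}

\begin{lemma}\label{cartier}
Let $L/L_0$ be a finite extension of fields of characteristic $p$ with $L^p\subset L_0$, and let $x_1,\dots,x_r$ be a $p$-basis of $L/L_0$. For any $y_1,\dots,y_r\in L$, the forms $x_i^{p-1}dx_i-dy_i$ are an $L$-basis of $\Omega^1_{L/L_0}$.
\end{lemma}

\begin{proof}
The monomials in the $x_i$ with all exponents below $p$ are an $L_0$-basis of $L$, and the $dx_i$ are an $L$-basis of $\Omega^1_{L/L_0}$. The forms $x_i^{p-1}dx_i$ are closed. So the wedge product of the given forms differs from
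\[
(x_1\cdots x_r)^{p-1}dx_1\wedge\dots\wedge dx_r
\]
by an exact form. The monomial $(x_1\cdots x_r)^{p-1}$ does not occur in any partial derivative. Hence the wedge product is nonzero.
\end{proof}

\subsection{The lifting theorem}

\begin{theorem}\label{core}
In the situation of Notation~\ref{setup}, the following hold.
\begin{enumerate}
\item For $m>N$, every $x\in C_m$ is congruent modulo $\pi^{m-N}$ to an element of $O^\sharp$.
\item The ring $O^\sharp$ is a complete discrete valuation ring with uniformizer $\pi$ and residue field $E_\infty=E_{N+1}$.
\item We have $E^{p^h}\subset E_\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first show that $d_n=0$ for all $n>N$. Since the $E_n$ stabilize, only finitely many $d_n$ are nonzero. Suppose that the last nonzero one has index $n>N$. By Lemma~\ref{bockstein}, $E_{n+1}=E_\infty$ and $T_{n+e}=T_n$.

Let $x\in E_n$. Lemma~\ref{power}(2) shows that $x^p\in E_\infty$, and that $x^{p-1}d_nx$ lies in
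\[
T_{n+e}/T_{n-1}=T_n/T_{n-1}=d_n(E_n).
\]
Choose a $p$-basis $x_1,\dots,x_r$ of $E_n/E_\infty$, and choose $y_i\in E_n$ with $x_i^{p-1}d_nx_i=d_ny_i$. The derivation $d_n$ kills $E_\infty$, so it factors through an $E_n$-linear map on $\Omega^1_{E_n/E_\infty}$. This linear map kills each $x_i^{p-1}dx_i-dy_i$. By Lemma~\ref{cartier} it is zero, a contradiction.

Thus $T_m=T_N$ for all $m\geq N$. Given $x\in C_m$ with $m>N$, choose $z\in C_N$ with $\delta_N(z)=\delta_m(x)$. Then $x-\pi^{m-N}z\in C_{m+1}$. Repeating this gives a Cauchy sequence with limit in $O^\sharp$, which proves (1).

The completions $\widehat C$ and $\widehat{C'}$ have no $\pi$-torsion. So $O^\sharp$ is a closed subring of $\widehat C$ with $O^\sharp\cap\pi^n\widehat C=\pi^nO^\sharp$. By (1), its image in $C/\pi$ is the field $E_{N+1}=E_\infty$. This proves (2).

For (3), let $x\in C_1$. Since $p^j\leq e/(p-1)$ for $0\leq j<h$, Lemma~\ref{power}(1) gives $x^{p^h}\in C_{p^h}$. As $p^h>N$, we have $E_{p^h}=E_\infty$.
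\end{proof}

\subsection{The boundary case}
The $p$-th power map of $C'/\pi$ preserves $T_0=\partial(C/\pi)$. It therefore induces a $p$-semilinear operator $\varphi$ on the $E$-vector space $(C'/\pi)/T_0$.

\begin{proposition}\label{boundary}
Suppose that $e=p-1$ and $E\neq E_\infty$. Then the $E$-span $V$ of $d_1(E)$ is nonzero, finite-dimensional and $\varphi$-stable, and $\varphi(V)$ spans $V$.
\end{proposition}

\begin{proof}
Here $N=h=1$. So $E_2=E_\infty\supset E^p$, $d_1\neq0$ and $T_p=T_1$. The space $V$ is the image of the linear map $\lambda$ on $\Omega^1_{E/E_\infty}$ induced by $d_1$. For a $p$-basis $(x_i)$ of $E/E_\infty$, Lemma~\ref{power}(3) gives $y_i\in E$ with
\[
\varphi(d_1x_i)=-\bar u\,\lambda(x_i^{p-1}dx_i-dy_i).
\]
The $d_1x_i$ span $V$. By Lemma~\ref{cartier}, so do the right-hand sides.
\end{proof}

\section{Geometric applications}\label{sec-geom}

\subsection{Stein factorization}

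\begin{theorem}\label{stein}
Let $f\colon\cX\to\cZ$ and $Z'$ be as in Theorem~\ref{intro-stein}. Then $\cZ_0$ is integral and $k(Z')^{p^h}\subset k(\cZ_0)$. If $e=p-1$ and $k(Z')\neq k(\cZ_0)$, then the geometric generic fibre $Y$ of $\cX_0\to Z'$ has $\rH^1_{\text{\rm\'et}}(Y,\mathbb Z/p)\neq0$.
\end{theorem}

\begin{proof}
The sheaf $\cO_\cZ/\pi$ embeds in $f_*\cO_{\cX_0}$, so $\cZ_0$ is integral. Let $O$ be the local ring of $\cZ$ at the generic point of $\cZ_0$. It is a discrete valuation ring with uniformizer $\pi$, and so has ramification index $e$.

Apply Example~\ref{cech} to $U=\cX\times_\cZ\Spec O$. We have $E=k(Z')$, and the theorem on formal functions gives $O^\sharp=\widehat O$. Thus $E_\infty=k(\cZ_0)$, and Theorem~\ref{core}(3) gives the inclusion.

In the boundary case the elements $\delta_1(x)$ are \v Cech cocycles. So the space $V$ of Proposition~\ref{boundary} lies in $\rH^1(U,\cO/\pi)$. Hence Frobenius is not nilpotent on the finite-dimensional space
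\[
\rH^1(Y,\cO_Y)=\rH^1(U,\cO/\pi)\otimes_E\overline E .
\]
It therefore has a nonzero fixed vector, and the Artin--Schreier sequence finishes the proof.
\end{proof}

\subsection{Albanese varieties}

\begin{corollary}\label{albanese}
Let $\cX$ be proper and flat over $\cO_K$ with $\cX_0$ integral. Let $g\colon\cX\to\cA$ be a morphism to an abelian scheme such that $g_{\overline K}$ factors through no isogeny onto $\cA_{\overline K}$ of degree greater than $1$. If $g_0=\psi\circ g'$ for an isogeny $\psi\colon A'\to\cA_0$, then $\ker\psi$ is infinitesimal of height at most $h$. In particular it is killed by $p^h$.
\end{corollary}

An Albanese morphism satisfies the hypothesis on $g_{\overline K}$, by its universal property.

\begin{proof}
Let $n=\deg\psi$ and write $[n]=\psi\circ\psi'$. Consider
\[
f\colon\cX\times\cA\to\cA,\qquad(x,a)\mapsto g(x)+na .
\]
The scheme $X_{\overline K}$ is connected and reduced, because $\cX_0$ is. The $\cA_K[n]$-torsor $g_K^*[n]$ over $X$ is geometrically connected, by the hypothesis on $g$. After the \'etale base change $[n]$, the map $f_K$ becomes a product with this torsor as fibre. So $f_{K*}\cO=\cO$. Since $\cA$ is normal, $f_*\cO=\cO$.

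On the special fibre, $f_0$ is the composite of the surjection $g'+\psi'\colon\cX_0\times\cA_0\to A'$ with the finite map $\psi$. Hence $k(A')\subset k(Z')$, and Theorem~\ref{stein} gives $k(A')^{p^h}\subset k(\cA_0)$. This says that the $h$-fold Frobenius of $A'$ factors through $\psi$.
\end{proof}

\begin{remark}
For smooth $\cX$, \cite[Theorem 1.3(1)]{LL} identifies the Dieudonn\'e module of the Albanese kernel, up to Frobenius twist, with the submodule killed by $u$ in the second Breuil--Kisin cohomology. That submodule is therefore killed by $p^h$. We make no claim about \cite[Question 1.12]{LL} beyond this.
\end{remark}

\subsection{Finite flat group schemes}

\begin{corollary}\label{groups}
Let $\rho\colon G_1\to G_2$ be a homomorphism of finite flat group schemes over $\cO_K$ with $\rho_K$ an isomorphism. Let $I\subset G_{2,k}$ be the image of $\rho_k$. Then $G_{2,k}/I$ is infinitesimal of height at most $h$.
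\end{corollary}

\begin{proof}
Embed $G_2$ in some $\GL_n$, and let $\cZ=\GL_n/G_2$. The map $\GL_n\to\cZ$ is a $G_2$-torsor, and $\cZ_0$ is integral. Let $O$ be the local ring of $\cZ$ at the generic point of $\cZ_0$, and let $\Spec C$ be the restriction of the torsor to $O$. Then $C$ is finite free over $O$, and $C/\pi$ is the function field $L$ of $\GL_{n,k}$.

Take $C'=C\otimes_{\cO_K}\cO(G_1)$, with $\alpha$ the inclusion and $\beta$ the coaction. Their equalizer is $O$, because $\rho_K$ is an isomorphism. As $C$ and $C'$ are finite over $O$, we get $O^\sharp=\widehat O$. Also $E=L^I$, so Theorem~\ref{core} gives $(L^I)^{p^h}\subset k(\cZ_0)$. Finally, the torsor property gives
\[
L^I\otimes_{k(\cZ_0)}L\cong\cO(G_{2,k}/I)\otimes_kL .
\]
All $p^h$-th powers in this $L$-algebra lie in $L$, which proves the claim.
\end{proof}

\section{Lifting sections after a fixed twist}\label{sec-lift}

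\begin{notation}\label{smooth}
From now on $\cX$ is smooth and projective over $\cO_K$, with connected fibres of dimension $n\geq1$. Write $Y=\cX_0$ and $\omega=\omega_{\cX/\cO_K}$, and fix a very ample line bundle $\cO(1)$ on $\cX$. For a power $q$ of $p$, let $F_q$ be the $q$-th power Frobenius of $Y$, and let $\Tr\colon F_{q*}\omega_Y\to\omega_Y$ be its trace map.
\end{notation}

\begin{theorem}\label{twist}
There are an integer $c\geq1$ and a nonzero $\sigma\in\rH^0(Y,\cO(c))$ with the following property. For every $m\geq0$, every line bundle $P$ on $\cX$ which is nef on $Y$, and every $s\in\rH^0(Y,\omega^m\otimes P)$, the section $\sigma s$ lifts.
\end{theorem}

We use two vanishing theorems.

\begin{theorem}[{Fujita \cite{Fuj}}]\label{fujita}
For a coherent sheaf $\cF$ on $Y$ there is $t_0$ such that $\rH^i(Y,\cF\otimes P(t))=0$ for all $i>0$, all $t\geq t_0$ and all nef line bundles $P$.
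\end{theorem}

\begin{theorem}[{Bhatt \cite[Theorem 1.2(1)]{Bha}}]\label{bhatt}
Let $\cX'$ be an integral proper flat $\cO_K$-scheme, and let $M$ be a semiample and big line bundle on $\cX'$. There is a finite surjection $\cX''\to\cX'$ such that pullback kills the torsion submodule of $\rH^*(\cX',M^{-1})$.
\end{theorem}

\subsection{Adding one copy of the canonical bundle}
The following lemma is standard in the theory of Frobenius-stable sections; compare \cite{Sch} and \cite[Theorem D]{BMP}.

\begin{lemma}\label{stable}
There is $a\geq1$ such that the following hold for every $t\geq a$.
\begin{enumerate}
\item For each effective divisor $D$ on $Y$ and all large $q$, the map
\[
\Tr\colon\rH^0(Y,\omega(-D)\otimes\cO(qt))\to\rH^0(Y,\omega(t))
\]
is surjective.
\item For each finite surjection $g\colon Y'\to Y$ with $Y'$ integral, the pullback $\rH^n(Y,\cO(-t))\to\rH^n(Y',g^*\cO(-t))$ is injective.
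\end{enumerate}
\end{lemma}

\begin{proof}
Put $Q=\omega_Y(n+1)$ and $\mathcal G=F_{q*}(\omega_Y(-D))$. The map $\Tr\colon\mathcal G\to\omega_Y$ is surjective once $q$ exceeds all multiplicities of $D$. For large $q$, Serre vanishing makes $\mathcal G$ $(n+1)$-regular. So the image $W$ of $\rH^0(\mathcal G(n+1))$ in $\rH^0(Q)$ generates $Q$.

The image of the map in (1) contains $W\cdot\rH^0(\cO(t-n-1))$. By the Koszul complex of $W\otimes\cO\to Q$, this product is all of $\rH^0(\omega_Y(t))$ provided that
\[
\rH^i(Y,Q^{-i}(t-n-1))=0\qquad(1\leq i\leq n).
\]
This condition does not involve $D$, $q$ or $W$, and it holds for all large $t$. This proves (1).

For (2), a splitting of $\cO_Y\to g_*\cO_{Y'}$ at the generic point gives an effective $D$ and a map $g_*\cO_{Y'}\to\cO_Y(D)$ extending the inclusion of $\cO_Y$. So a class that dies on $Y'$ is killed by the Frobenius map
\[
\rH^n(Y,\cO(-t))\to\rH^n(Y,\cO(-qt)\otimes\cO(D))
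\]
for every $q$. This map is Serre dual to the one in (1), so it is injective for large $q$.
\end{proof}

The next proposition is a form of the lifting theorems of \cite{BMP,TY}. We derive it directly from Theorem~\ref{bhatt}.

\begin{proposition}\label{step}
Let $a$ be as in Lemma~\ref{stable}, let $L$ be a line bundle on $\cX$, and let $v\in\rH^0(Y,L)$. If all sections in $v\cdot\rH^0(Y,\cO(a))$ lift, then so do all sections in $v\cdot\rH^0(Y,\omega(a))$.
\end{proposition}

\begin{proof}
We may assume $v\neq0$. Lift a basis of $v\cdot\rH^0(Y,\cO(a))$ to sections of $L(a)$. Let $\mathfrak a$ be their base ideal, and let $\mu\colon\cX'\to\cX$ be its blow-up. The line bundle $M=\mathfrak a\cO_{\cX'}\otimes\mu^*(L(a))$ is globally generated.

The ideal $\mathfrak a\cO_Y$ is generated by $v$, hence invertible. So the strict transform of $Y$ gives a closed immersion $\iota\colon Y\to\cX'$, and multiplication by $v$ identifies $\cO_Y(a)$ with $\iota^*M$. The degree of $M$ on the fibres of $\cX'$ is at least the degree of $\cO_Y(a)$, so $M$ is big.

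Take $\cX''$ as in Theorem~\ref{bhatt}, and an integral closed subscheme $Y'\subset\cX''$ mapping onto $\iota(Y)$. By Lemma~\ref{stable}(2), the restriction map
\[
\iota^*\colon\rH^n(\cX',M^{-1})\to\rH^n(Y,\cO(-a))
\]
kills the torsion submodule. Let $\xi\in\rH^0(Y,\omega(a))$, viewed by Serre duality as a linear form on the target. Then $\xi\circ\iota^*$ factors through a free $\cO_K$-module, so it lifts to a linear form $\rH^n(\cX',M^{-1})\to\cO_K$.

Let $f\colon\cX'\to\Spec\cO_K$ be the structure map. Cohomology on $\cX'$ vanishes above degree $n$, so Grothendieck duality turns this linear form into a morphism $M^{-1}\to f^!\cO_K[-n]$. Its composite with $f^!\cO_K[-n]\to f^!k[-n]$ corresponds to $\xi\circ\iota^*$, and therefore equals
\[
M^{-1}\to\iota_*\cO_Y(-a)\xrightarrow{\ \xi\ }\iota_*\omega_Y\to f^!k[-n].
\]

Now restrict to the open set of $\cX$ on which $\mathfrak a$ is invertible. There $\mu$ is an isomorphism and $f^!\cO_K[-n]=\omega$, so we obtain a section of $\omega\otimes M\subset\omega\otimes L(a)$. The complement has codimension at least $2$, so this section extends to $\cX$. Near the generic point of $Y$, the last arrow displayed above is the identity of $\omega_Y$. Hence the section restricts to $v\xi$.
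\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem~\ref{twist}]
Enlarge $a$ so that $\omega_Y(a)$ is globally generated and $\rH^1(Y,\omega\otimes P(t))=0$ for all nef $P$ and all $t\geq a$. Then every section of such an $\omega\otimes P(t)$ lifts.

Let $\mathcal K$ be the kernel of $\rH^0(Y,\omega(a))\otimes\cO_Y\to\omega_Y(a)$. Choose the first $n$ terms of a resolution of $\mathcal K$ by sums of bundles $\cO(-b_i)$, and fix $b\geq1$ larger than all the $b_i$. Suppose that a vector bundle $\cF$ on $Y$ satisfies
\begin{equation}\label{van}
\rH^i(Y,\cF(t))=0\qquad\text{for all }i,t\geq1.
\end{equation}
Chasing through the resolution gives $\rH^1(\cF(b)\otimes\mathcal K)=0$. So the map
\begin{equation}\label{mult}
\rH^0(\cF(b))\otimes\rH^0(\omega_Y(a))\to\rH^0(\cF\otimes\omega_Y(a+b))
\end{equation}
is surjective.

We claim that $s\cdot\rH^0(Y,\omega(a+b))$ lifts for every $s$ as in the theorem. The case $m=0$ was settled above, so let $m\geq1$. For $0\leq j\leq m$ put $\nu_j=\lceil jq/m\rceil$, and define on $Y$
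\[
\cF_j=F_{q*}\big(\omega^{1+jq-m\nu_j}\otimes P^{q-\nu_j}\big),
\]
\[
\theta_j\colon\cF_j\xrightarrow{\ s^{\nu_j}\ }F_{q*}(\omega^{1+jq}\otimes P^q)\xrightarrow{\ \Tr\ }\omega^{1+j}\otimes P .
\]
The exponent $1+jq-m\nu_j$ lies in $(1-m,1]$, and $q-\nu_j\geq0$. So by Theorem~\ref{fujita} we can fix $q$ so large that every $\cF_j$ satisfies \eqref{van}. We also take $q$ large enough for Lemma~\ref{stable}(1) with $D=0$ and $t=a+b$.

Let $W_j(t)\subset\rH^0(Y,\omega^{1+j}\otimes P(t))$ be the image of $\rH^0(\cF_j(t))$ under $\theta_j$. We have
\begin{align*}
W_j(b)\cdot\rH^0(\cO_Y(a))&\subset W_j(a+b),\\
W_{j+1}(a+b)&\subset W_j(b)\cdot\rH^0(\omega_Y(a)).
\end{align*}
The first inclusion holds because $\theta_j$ is $\cO_Y$-linear. For the second, multiplication by $s^{\nu_{j+1}-\nu_j}$ gives a map $\cF_{j+1}\to\cF_j\otimes\omega_Y$ whose composite with $\theta_j\otimes1$ is $\theta_{j+1}$. Now apply \eqref{mult}.

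The space $W_0(a+b)$ lifts, by the choice of $a$. If $W_j(a+b)$ lifts, then the first inclusion lets us apply Proposition~\ref{step} to every $v\in W_j(b)$, and the second shows that $W_{j+1}(a+b)$ lifts. Since $\nu_m=q$, we have
\[
W_m(a+b)=s\cdot\Tr\rH^0\big(Y,\omega(q(a+b))\big)=s\cdot\rH^0(Y,\omega(a+b)).
\]
This proves the claim.

Finally, let $\sigma$ be the product of a nonzero section of $\omega_Y(a+b)$ with a nonzero liftable section of $\omega^{-1}_Y(c-a-b)$, for some large $c$.
\end{proof}

\section{The Iitaka fibration}\label{sec-iitaka}

We keep Notation~\ref{smooth}. Let $H$ be a line bundle on $\cX$ which is nef on $Y$, and put $L=\omega\otimes H$.

\begin{definition}
We say that $L$ \emph{has a good model} if there is a birational contraction $X_{\overline K}\dashrightarrow X'$ to a normal projective variety with two properties: the pushforward $L'$ of a divisor of $L$ is $\mathbb Q$-Cartier and semiample, and $\rH^0(X_{\overline K},L^m)=\rH^0(X',mL')$ for all $m\geq0$.
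\end{definition}

For $H=\cO$, a good minimal model of $X_{\overline K}$ is such an $X'$. Consider the graded domains
\[
R=\bigoplus_{m\geq0}\rH^0(\cX,L^m),\qquad
\overline R=R/\pi R\ \subset\ R'=\bigoplus_{m\geq0}\rH^0(Y,L^m).
\]
Thus $\overline R$ is the ring of sections that lift.

\begin{theorem}\label{iitaka}
Suppose that $L$ has a good model. Let $\kappa$ be the Iitaka dimension of $L$ on $X$, and let $\ell_0$ be the greatest common divisor of the $m>0$ with $\rH^0(X,L^m)\neq0$.
\begin{enumerate}
\item The extension $\Frac R'/\Frac\overline R$ is finite, and $(\Frac R')^{p^h}\subset\Frac\overline R$.
\item There is an integer $\gamma\geq0$ such that, for $m$ divisible by $\ell_0$,
\[
\dim\rH^0(Y,L^m)=p^\gamma\dim\rH^0(X,L^m)+O(m^{\kappa-1}).
\]
\item If $e<p-1$, then the same formula holds with $\gamma=0$ and for all $m$.
\end{enumerate}
\end{theorem}

Theorem~\ref{intro-pluri} is the case $H=\cO$. We assume for the rest of the section that $L$ has a good model.

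\subsection{Three sequences of ranks}
The ideal $\pi R$ is prime and $R$ is $\pi$-adically separated. So the localization $O=R_{\pi R}$ is a discrete valuation ring with uniformizer $\pi$. Its fraction field is $F=\Frac R$, and its residue field is $\overline F=\Frac\overline R$. For $j\geq0$ put
\[
M_j=\bigoplus_{m\geq0}\rH^0(\cX,L^m(j)),\qquad
\overline M_j=M_j/\pi\ \subset\ M'_j=\bigoplus_{m\geq0}\rH^0(Y,L^m(j)).
\]
Let $r_j$ be the rank of $M_j$ over $R$. Let $\bar r_j$ and $r'_j$ be the ranks of $\overline M_j$ and $M'_j$ over $\overline R$.

\begin{lemma}\label{generic}
The $K$-algebra $R_K$ is finitely generated of dimension $\kappa+1$, each $M_{j,K}$ is a finite $R_K$-module, and $r_j=O(j^n)$.
\end{lemma}

\begin{proof}
We may work over $\overline K$. There $R_{\overline K}$ is the section ring of the semiample divisor $L'$, which gives the first assertion. Let $g\colon X'\to Z=\Proj R_{\overline K}$ be the associated morphism, and choose $\ell$ with $\cO(\ell L')=g^*\cO_Z(1)$ for a very ample $\cO_Z(1)$.

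Choose a Cartier divisor $D$ on $X'$ that dominates the pushforward of a divisor of $\cO(1)$. Then $M_{j,\overline K}$ is a submodule of
\[
\bigoplus_{m\geq0}\rH^0(X',mL'+jD)
=\bigoplus_{0\leq i<\ell}\ \bigoplus_{m\geq0}\rH^0\big(Z,g_*\cO(iL'+jD)\otimes\cO_Z(m)\big).
\]
This module is finite over the $\ell$-th Veronese subring. Its rank over that subring is $\sum_i\dim\rH^0(X'_\eta,iL'+jD)$, where $X'_\eta$ is the generic fibre of $g$. This sum is $O(j^n)$.
\end{proof}

Fix $c$ and $\sigma$ as in Theorem~\ref{twist}. Taking $P=H^m(j)$ there, we get
\begin{equation}\label{sigma}
\sigma M'_j\subset\overline M_{j+c}\qquad(j\geq0).
\end{equation}

\begin{lemma}\label{ranks}
We have $\bar r_j\leq r_j$ and $r'_j\leq r_{j+c}$. The ring $E=R'\otimes_{\overline R}\overline F$ equals $\Frac R'$ and is finite over $\overline F$. The field $\overline F$ has transcendence degree $\kappa+1$ over $k$.
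\end{lemma}

\begin{proof}
In the torsion-free $O$-module $M_j\otimes_RO$, elements that are independent modulo $\pi$ are independent. So $\bar r_j\leq r_j$. By \eqref{sigma}, $r'_j\leq\bar r_{j+c}\leq r_{j+c}$. For $j=0$ this shows that the domain $E$ is finite over $\overline F$, so it is a field.

Let $\kappa'+1$ be the common transcendence degree of $E$ and $\overline F$. Algebraically independent elements of $\overline F$ lift to algebraically independent elements of $F$, so $\kappa'\leq\kappa$. Iitaka's estimate $\dim\rH^0(Y,L^m)=O(m^{\kappa'})$ holds in any characteristic \cite[\S8]{Cut}. Since $\dim\rH^0(Y,L^m)\geq\dim\rH^0(X,L^m)$, we get $\kappa'\geq\kappa$.
\end{proof}

\subsection{Formal functions}
Let $\mathbb X=\Spec_\cX\bigoplus_{m\geq0}L^m$. This scheme is smooth over $\cO_K$, and its ring of global functions is $R$. Put $U=\mathbb X\otimes_RO$. By flat base change,
\[
\rH^0(U,\cO(j))=M_j\otimes_RO,\qquad
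\rH^0(U,\cO(j)/\pi)=M'_j\otimes_{\overline R}\overline F .
\]
By Lemma~\ref{ranks}, Example~\ref{cech} and Theorem~\ref{core} apply to $U$. We obtain a complete discrete valuation ring $O^\sharp\supset\widehat O$ whose residue field satisfies $\overline F\subset E_\infty\subset E$. The scheme $U$ need not be proper over $O$, so the equality $E_\infty=\overline F$ requires proof.

Let $\Lambda$ be the function field of $\mathbb X$, with the discrete valuation defined by the special fibre, and let $\widehat\Lambda$ be its completion. Restriction to the generic point of the special fibre embeds $F^\sharp=\Frac O^\sharp$ in $\widehat\Lambda$ as a valued field.

\begin{lemma}\label{disjoint}
The subfields $\Lambda$ and $F^\sharp$ of $\widehat\Lambda$ are linearly disjoint over $F$.
\end{lemma}

\begin{proof}
Since $\mathbb X$ is normal, $R$ is integrally closed in $\Lambda$. So $F$ is algebraically closed in $\Lambda$. As the characteristic is $0$, the extension $\Lambda/F$ is regular. Its transcendence degree is $n-\kappa$.

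By Lemma~\ref{ranks}, the residue field of $\Lambda$ also has transcendence degree $n-\kappa$ over $\overline F$, and hence over $E_\infty$. Lift a transcendence basis to $\Lambda$. The lifts are algebraically independent over $F^\sharp$: a relation could be scaled to have integral coefficients, not all divisible by $\pi$, and then reduced. They therefore form a transcendence basis of $\Lambda/F$ that stays algebraically independent over $F^\sharp$. For a regular extension this implies linear disjointness \cite[Ch.~VIII, Theorem 4.12]{Lan}.
\end{proof}

\begin{proposition}\label{formal}
We have $E_\infty=\overline F$, and $\bar r_j=r_j$ for all $j$.
\end{proposition}

\begin{proof}
Let $g=[E_\infty:\overline F]$, and consider the $O^\sharp$-module
\[
M_j^\sharp=\varprojlim_t\rH^0(U,\cO(j)/\pi^t).
\]
It is $\pi$-adically separated, and $M_j^\sharp/\pi$ embeds in $\rH^0(U,\cO(j)/\pi)$. The latter has dimension $r'_j/g$ over $E_\infty$. So $M_j^\sharp$ is generated by at most $r'_j/g$ elements.

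Trivializing $\cO(1)$ at the generic point of $Y$ gives an $O^\sharp$-linear map $M_j^\sharp\to\widehat\Lambda$ that extends an inclusion $M_j\subset\Lambda$. By Lemma~\ref{disjoint}, $M_j$ spans an $F^\sharp$-space of dimension $r_j$. Therefore
\[
g\,r_j\leq r'_j\leq r_{j+c}\qquad(j\geq0).
\]
Since $r_0=1$, this gives $r_{jc}\geq g^j$. Lemma~\ref{generic} forces $g=1$.

Likewise, the completion of $M_j\otimes_RO$ is generated by $\bar r_j$ elements over $\widehat O$, and its image in $\widehat\Lambda$ contains $M_j$. So Lemma~\ref{disjoint} gives $\bar r_j\geq r_j$. The reverse inequality is in Lemma~\ref{ranks}.
\end{proof}

\subsection{Counting sections}

\begin{proof}[Proof of Theorem~\ref{iitaka}]
Part (1) follows from Lemma~\ref{ranks}, Proposition~\ref{formal} and Theorem~\ref{core}(3).

Write $P(m)=\dim\rH^0(X,L^m)=\dim\overline R_m$. Choose homogeneous $s_1,\dots,s_d\in R'$ that form a basis of $E$ over $\overline F$, with $s_1=1$. By \eqref{sigma}, the elements $\mu_i=\sigma s_i$ lie in $\overline M_c$. Complete them by homogeneous elements of $\overline M_c$ to a basis $\mu_1,\dots,\mu_r$ of $\overline M_c\otimes\overline F$. Here $r=r_c$, by Proposition~\ref{formal}.

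Homogeneous lifts $\tilde\mu_i\in M_c$ are independent over $R$, and there are $r_c$ of them. So $M_{c,K}/\bigoplus R_K\tilde\mu_i$ is a torsion $R_K$-module, finitely generated by Lemma~\ref{generic}. Its Hilbert function is therefore $O(m^{\kappa-1})$. The graded pieces of $R$ and $M_c$ are finite free over $\cO_K$, so $\overline M_c/\bigoplus\overline R\mu_i$ has the same Hilbert function.

The module $\sigma R'$ lies in the $\overline F$-span of $\mu_1,\dots,\mu_d$. Hence multiplication by $\sigma$ gives an injection
\[
R'\Big/\bigoplus_{i\leq d}\overline Rs_i\ \hookrightarrow\ \overline M_c\Big/\bigoplus_{i\leq r}\overline R\mu_i .
\]
It follows that
\begin{equation}\label{count}
\dim\rH^0(Y,L^m)=\sum_{i=1}^dP(m-\deg s_i)+O(m^{\kappa-1}).
\end{equation}
If $e<p-1$, then $h=0$ and $d=1$. This proves (3).

For (2), let $\ell_0\mid m$. The terms of \eqref{count} with $\ell_0\nmid\deg s_i$ vanish. Each remaining term is $P(m)+O(m^{\kappa-1})$. Indeed, every multiple of $\ell_0$ is a difference of degrees of nonzero homogeneous elements of $R_K$, and multiplication by such an element is injective with torsion cokernel.

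The remaining $s_i$ form a basis of $\big(\bigoplus_{\ell_0\mid t}R'_t\big)\otimes_{\overline R}\overline F$. This is a field between $\overline F$ and $E$, so by (1) its degree is a power of $p$.
\end{proof}

\section{Two examples}

Both examples use an action of $\mathbb Z/q$ through the homomorphism $\mathbb Z/q\to\mu_q$ over $W(k)[\zeta_q]$, as in \cite[\S2.1]{BMS} and \cite[\S6]{LL}. Let $\mathcal E$ be the canonical lift of an ordinary elliptic curve over $k$. For every power $q$ of $p$ it contains $\mathbb Z/q$ as a closed subgroup scheme, which acts freely by translation.

\begin{example}[The height $h$ is attained]\label{ex-ruled}
This is the surface underlying Brivio's example \cite{Bri}. Let $q=p^h$ with $h\geq1$, and let $\cO_K=W(k)[\zeta_q]$, so that $e=p^{h-1}(p-1)$. Put
\[
\cX=(\mathcal E\times\mathbb P^1)/(\mathbb Z/q),
\]
where the generator acts on $\mathbb P^1$ by $t\mapsto\zeta_qt$. The function $t^q$ defines a morphism $f\colon\cX\to\mathbb P^1$ with $f_*\cO=\cO$.

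The special fibre is $\big(\mathcal E_0/(\mathbb Z/q)\big)\times\mathbb P^1$, and the Stein factorization of $f_0$ gives the extension $k(t)/k(t^q)$. So Theorem~\ref{stein} is sharp.

The bundle $H=\omega^{-1}\otimes f^*\cO(1)$ is nef, since its pullback to $\mathcal E\times\mathbb P^1$ is $\cO(q+2)$. For $L=\omega\otimes H$, the spaces of sections of $L^m$ on the generic and special fibres have dimensions $m+1$ and $qm+1$. So Theorem~\ref{iitaka}(1) is sharp as well.
\end{example}

\begin{example}[Plurigenera at $e=p-1$]\label{ex-torsion}
Let $\cO_K=W(k)[\zeta_p]$ and $\lambda=\zeta_p-1$. For odd $p$, let $J$ be the Jacobian of the hyperelliptic curve
\[
x^2=\lambda^{-p}\big((1+\lambda y)^p-1\big).
\]
This is the standard smooth lift of $x^2=y^p-y$. The automorphism $y\mapsto\zeta_py+1$ multiplies $z=1+\lambda y$ by $\zeta_p$. The forms $z^{i-1}dz/x$ with $1\leq i\leq(p-1)/2$ are a basis of the regular differentials on the generic fibre. So the automorphism acts on the volume form of $J$ by $\zeta_p^{(p^2-1)/8}\neq1$. For $p=2$, let $J$ be an elliptic curve over $\cO_K$ with the automorphism $-1$.

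The quotient $\cX=(J\times\mathcal E)/(\mathbb Z/p)$ is smooth and projective, with torsion canonical bundle. The character on the volume form is nontrivial over $K$ and trivial over $k$. So $P_m(\cX_0)=1$ for all $m$, while $P_m(X)=0$ for $p\nmid m$.

Now multiply $\cX$ by $\kappa$ smooth curves of genus $2$. The product has semiample canonical bundle and Kodaira dimension $\kappa$. For $m\geq2$ prime to $p$, the plurigenera of its two fibres differ by $(2m-1)^\kappa$. So the hypothesis $e<p-1$ in Theorem~\ref{intro-pluri}(1) cannot be relaxed to $e\leq p-1$.
\end{example}

\begin{thebibliography}{BCHM10}

\bibitem[BBS21]{BBS} F.~Bernasconi, I.~Brivio and L.~Stigant, \emph{Abundance theorem for threefolds in mixed characteristic}, arXiv:2111.08970.

\bibitem[Bha20]{Bha} B.~Bhatt, \emph{Cohen--Macaulayness of absolute integral closures}, arXiv:2008.08070.

\bibitem[BMP+20]{BMP} B.~Bhatt, L.~Ma, Zs.~Patakfalvi, K.~Schwede, K.~Tucker, J.~Waldron and J.~Witaszek, \emph{Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic}, arXiv:2012.15801.

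\bibitem[BMS18]{BMS} B.~Bhatt, M.~Morrow and P.~Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018).

\bibitem[BCHM10]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[Bon06]{Bon} M.~Bondarko, \emph{The generic fibre of finite group schemes; a ``finite wild'' criterion for good reduction of abelian varieties}, Izv. Math. 70 (2006).

\bibitem[Bri20]{Bri} I.~Brivio, \emph{Invariance of plurigenera fails in positive and mixed characteristic}, arXiv:2011.10226.

\bibitem[Bro61]{Bro} W.~Browder, \emph{Torsion in $H$-spaces}, Ann. of Math. 74 (1961).

\bibitem[Cut14]{Cut} S.~D.~Cutkosky, \emph{Asymptotic multiplicities of graded families of ideals and linear series}, Adv. Math. 264 (2014).

\bibitem[EH21]{EH} A.~Egbert and C.~Hacon, \emph{Invariance of certain plurigenera for surfaces in mixed characteristics}, Nagoya Math. J. 243 (2021).

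\bibitem[Fuj83]{Fuj} T.~Fujita, \emph{Vanishing theorems for semipositive line bundles}, in Algebraic Geometry (Tokyo/Kyoto, 1982), Lecture Notes in Math. 1016, Springer, 1983.

\bibitem[Has18]{Has} K.~Hashizume, \emph{On the non-vanishing conjecture and existence of log minimal models}, Publ. Res. Inst. Math. Sci. 54 (2018).

\bibitem[KU85]{KU} T.~Katsura and K.~Ueno, \emph{On elliptic surfaces in characteristic $p$}, Math. Ann. 272 (1985).

\bibitem[Lan02]{Lan} S.~Lang, \emph{Algebra}, revised third edition, Springer, 2002.

\bibitem[LL22]{LL} S.~Li and T.~Liu, \emph{On the $u^\infty$-torsion submodule of prismatic cohomology}, arXiv:2204.03411.

\bibitem[Ope26]{OAI} OpenAI, \emph{Log abundance in characteristic zero}, preprint, 24 September 2026.

\bibitem[Pau07]{Pau} M.~P\u aun, \emph{Siu's invariance of plurigenera: a one-tower proof}, J. Differential Geom. 76 (2007).

\bibitem[Ray70]{Ray70} M.~Raynaud, \emph{Sp\'ecialisation du foncteur de Picard}, Publ. Math. IH\'ES 38 (1970).

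\bibitem[Ray74]{Ray74} M.~Raynaud, \emph{Sch\'emas en groupes de type $(p,\dots,p)$}, Bull. Soc. Math. France 102 (1974).

\bibitem[Ray79]{Ray79} M.~Raynaud, \emph{``$p$-torsion'' du sch\'ema de Picard}, Ast\'erisque 64 (1979).

\bibitem[Sch14]{Sch} K.~Schwede, \emph{A canonical linear system associated to adjoint divisors in characteristic $p>0$}, J. Reine Angew. Math. 696 (2014).

\bibitem[Siu98]{Siu98} Y.-T.~Siu, \emph{Invariance of plurigenera}, Invent. Math. 134 (1998).

\bibitem[Siu02]{Siu02} Y.-T.~Siu, \emph{Extension of twisted pluricanonical sections with plurisubharmonic weight and invariance of semipositively twisted plurigenera for manifolds not necessarily of general type}, in Complex Geometry (G\"ottingen, 2000), Springer, 2002.

\bibitem[Suh08]{Suh} J.~Suh, \emph{Plurigenera of general type surfaces in mixed characteristic}, Compos. Math. 144 (2008).

\bibitem[TY23]{TY} T.~Takamatsu and S.~Yoshikawa, \emph{Minimal model program for semi-stable threefolds in mixed characteristic}, J. Algebraic Geom. 32 (2023).

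\bibitem[VZ12]{VZ} A.~Vasiu and T.~Zink, \emph{Boundedness results for finite flat group schemes over discrete valuation rings of mixed characteristic}, J. Number Theory 132 (2012).

\end{thebibliography}
\end{document}
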